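\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Hil}{{\mathcal H}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\Href}{H_{\rm ref}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\supp}{{\rm supp}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic completeness of $N$-particle states\\
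of interacting lattice Fermi fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove asymptotic completeness, up to an energy that admits any prescribed
number of particles, for weakly coupled translation invariant Fermi fields on
the lattice in three or more dimensions. The interaction may polarize the
vacuum and change the particle number.
\end{abstract}

\section{Introduction}

The Dirac field with a quartic self-interaction, regularized on the lattice
$\Z^3$, has the formal Hamiltonian
\begin{equation}
H=\sum_x\psi_x^*({\mathsf h}\psi)_x+\lambda\sum_x(\psi_x^*\beta\psi_x)^2 .
\tag{GN}
\end{equation}
Here $\psi_x$ is a four-component Fermi field, $\alpha_j,\beta$ are the Dirac
matrices, and ${\mathsf h}$ is Wilson's discretization of the Dirac operator of
mass $m>0$. Its symbol is
\[
{\mathsf h}(k)=\sum_{j=1}^3\alpha_j\sin k_j+\beta\,{\mathsf m}(k),\qquad
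{\mathsf m}(k)=m+\sum_{j=1}^3(1-\cos k_j).
\]
If $\lambda=0$, every state is a superposition of freely moving particles and
antiparticles. If $\lambda\ne0$, the interaction contains monomials of all the
types $a^{*4},a^{*3}a,\dots,a^4$ in their creation and annihilation operators.
The first type creates particles out of the free vacuum at every point of
space, so that $H$ is not an operator on the original Fock space. The second
surrounds each particle by a cloud and shifts its energy. Neither effect becomes
weaker when the particles move apart.

Scattering theory asks two questions about such a field. The first is whether
there are states which look like $N$ independent particles as $t\to\pm\infty$.
Given an isolated mass shell, this was answered by Haag~\cite{Ha} and
Ruelle~\cite{Ru}. For lattice systems see Yarotsky~\cite{Ya} and Bachmann,
Dybalski, Naaijkens~\cite{BDN}. The second question is whether these states span
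the Hilbert space. This property is called {\em asymptotic completeness}, and
it implies that the scattering matrix is unitary.

In quantum mechanics with short-range forces, completeness was proved at weak
coupling by Iorio and O'Carroll~\cite{IO}, and in general by Sigal and
Soffer~\cite{SS} and Graf~\cite{Gr}. In field theory it is a long-standing open
problem, even if the coupling is allowed to be small in terms of the energy. For
the weakly coupled $P(\phi)_2$ models it is known in the two-particle region by
Spencer, Zirilli~\cite{SZ}, and in the three-particle region by Combescure,
Dunlop~\cite{CD}. The program for more particles is described in~\cite{Ia}, and
a general criterion was found by Dybalski and G\'erard~\cite{DyG}. More is known
when one of the difficulties is absent. Derezi\'nski and G\'erard~\cite{DG}
treat interactions with a spatial cutoff, and Lechner~\cite{Le} treats
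integrable models, which have no particle production. In \cite{FGS}, \cite{DM} a
particle is coupled to an otherwise free field, in restricted energy ranges.
Botvich, Domnenkov and Malyshev~\cite{BDM} gave special examples with an
unbounded number of particles. We know of no completeness theorem beyond the
three-particle region for a translation invariant, non-integrable local field
whose interaction polarizes the vacuum.

Here we prove such a theorem for a class of Fermi fields which contains (GN).
The number of particles is arbitrary, and thresholds are not excluded. Two
limitations should be stated at once. The ultraviolet cutoff is kept, so the
models are not Poincar\'e invariant. Also, the coupling must be small in terms
of the energy range, so we do not obtain completeness at all energies for one
fixed $\lambda\neq0$.

The plan of the proof has a parallel in the work of Rodnianski, Schlag and
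Soffer~\cite{RSS1}, \cite{RSS2} on $N$-soliton states of NLS. A soliton, like a
dressed particle, has a self-interaction which does not decay in time. Those
authors remove it by modulation equations, solved under a bootstrap assumption.
They then compare the dynamics with a {\em reference Hamiltonian} which carries
the final parameters of the solitons rather than the initial ones. What remains
is controlled by the dispersive decay of a charge transfer model, and this decay
is integrable in three or more dimensions.

We carry out three analogous steps. The modulation equations correspond to a
flow in the coupling constant. The reference Hamiltonian is $\Href=\dG(\eps)$,
where $\eps$ is the energy of a dressed particle. The outcome is an exact
representation
\begin{equation}\label{eq:intro}
H=\Href+GKG,\qquad \|K\|\les|\lambda|,
\end{equation}
in which $G$ detects only pairs of nearby particles and particles of high
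momentum. Between two consecutive collisions which share a particle, that
particle travels from one moving center to another. The decay of this charge
transfer process, together with Kato's theory of smooth
perturbations~\cite{Ka}, gives completeness.

Most of the tools are known. As a formal power series, a transformation leading
to \eqref{eq:intro} goes back to Greenberg, Schweber~\cite{GS} and
Faddeev~\cite{Fa}, see also Hepp~\cite{He}. The flow is the quasi-adiabatic
continuation of Hastings and Wen~\cite{HW}, in the exact form of~\cite{BMNS}. Its
use in a bootstrap for the ground state gap is due to \cite{BHM}, \cite{MZ}. For
fermions the stability of that gap was proved in \cite{Has}, \cite{DS}. Energy
filters were applied to isolated excitations in~\cite{HMN}. The division into
three cases in Section~\ref{sec:free} is that of~\cite{IO}. The new point is that,
since total momentum is conserved, the flow which straightens the vacuum also
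straightens the mass shell, although the shell is embedded in the continuous
spectrum of $H$. This can be converted into \eqref{eq:intro} with bounds that are
uniform in the particle number, and no perturbation series has to be summed.

The paper is arranged as follows.

{\bf Section 2} states the theorems and explains their hypotheses.

{\bf Section 3} introduces the flow and the elementary bounds for sums of local
operators.

{\bf Section 4} shows, by a bootstrap on finite tori, that the flow decouples
the vacuum and the one-particle states.

{\bf Section 5} constructs the reference Hamiltonian and
proves~\eqref{eq:intro}.

{\bf Section 6} contains the dispersive and resolvent estimates.

{\bf Section 7} proves completeness.

{\bf Section 8} supplies the locality estimate used in Section~3.

{\bf Section 9} checks the hypotheses for (GN).

\section{Statement of results}

Let $d\ge3$ and $r\ge1$. Let $\F$ be the fermionic Fock space over
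$\ell^2(\Z^d;\C^r)$, with Fock vacuum $\Omega$, creation operators $a^*(f)$ and
number operator $N$. We write $a_{x\nu}=a(\delta_{x\nu})$, and $\A$ for the
$C^*$-algebra generated by these operators. Translations of $\A$ and of $\F$ are
both denoted by $T_x$. Functions on $\T^d$ act as Fourier multipliers. Consider
\begin{equation}\label{eq:H}
H=\dG(\omega)+\lambda\sum_{x\in\Z^d}T_x(v),
\end{equation}
where $\omega\in C^\infty(\T^d)$, $m:=\min\omega>0$, and $v\in\A$ is even,
self-adjoint and almost local (see below). The energy density is
\[
h_\lambda=h_0+\lambda v,\qquad h_0=\tfrac12\dG(p_0\omega+\omega p_0),
\]
where $p_0$ is the projection onto the site $0$. It generates a group
$\tau^\lambda_t$ of automorphisms of $\A$, see Lemma~\ref{lem:loc}. A
{\em vacuum} is a translation invariant state which minimizes the expectation
of~$h_\lambda$.

\begin{defi}\label{def:AC}
The model \eqref{eq:H} is {\em asymptotically complete below $E_0$} if the
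following hold.
\begin{enumerate}
\item There is a unique vacuum, and it is invariant under $\tau^\lambda_t$. Let
$\Hil$ be its GNS space, $\Omega_\lambda$ the cyclic vector, and $H_\lambda$ the
generator of time translations with $H_\lambda\Omega_\lambda=0$.
\item There are a smooth function $\eps>0$ on $\T^d$ and odd almost local
$b_1,\dots,b_r$ such that the operators
$b^*(f)=\sum f_\nu(x)T_x(b_\nu^*)$ obey the canonical anticommutation relations,
$b(f)\Omega_\lambda=0$, and
\[
H_\lambda b^*(f)\Omega_\lambda=b^*(\eps f)\Omega_\lambda
\quad\text{if}\quad \supp\hat f\subset\{\eps<E_0\}.
\]
\item Whenever $\sum_j\max_{\supp\hat f_j}\eps<E_0$, the limits
\begin{equation}\label{eq:HR}
\W_\pm\,a^*(f_1)\cdots a^*(f_n)\Omega=\lim_{t\to\pm\infty}
\tau_t^\lambda\big(b^*(e^{-it\eps}f_1)\cdots b^*(e^{-it\eps}f_n)\big)\Omega_\lambda
\end{equation}
exist. They define unitary maps
\[
\W_\pm:\ 1(\dG(\eps)<E_0)\F\longrightarrow 1(H_\lambda<E_0)\Hil
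\]
which intertwine $\dG(\eps)$ with $H_\lambda$, and translations with
translations.
\end{enumerate}
\end{defi}

Our main results are the following.

\begin{theorem}\label{thm:main1}
For every integer $n\ge1$ there is $m_0>0$ with the following property. If
$0<m<m_0$ and $|\lambda|\le\lambda_0(n,m)$, where $\lambda_0(n,m)>0$, then the
model {\rm(GN)} is asymptotically complete below $nm$.
\end{theorem}

The condition $m<m_0$ says that the energy $nm$ is small compared with the
inverse lattice spacing. Theorem~\ref{thm:main1} is a special case of a general
statement.

\begin{theorem}\label{thm:main2}
Let $0<E_0<E$. Impose the convexity condition \eqref{eq:conv}, the stability
condition \eqref{eq:stab} and the symmetry condition below. Then there is
$\lambda_0>0$ such that \eqref{eq:H} is asymptotically complete below $E_0$ for
$|\lambda|\le\lambda_0$. Moreover, $\|\eps-\omega\|_{C^s}\le C_s|\lambda|$ for
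all~$s$.
\end{theorem}

In particular, below $E_0$ the scattering matrix $\W_+^*\W_-$ is unitary, the
particles form no bound states, and the spectrum of $H_\lambda$ on
$\Omega_\lambda^\perp$ is absolutely continuous. We now go through the terms and
hypotheses used above.

\medskip
{\bf Almost local observables:}\ \ Let $B_n$ be the cube $\{|x|_\infty\le n\}$,
and let $\A_n$ be the algebra generated by the $a_{x\nu}$ with $x\in B_n$. It acts
on $\F_n=\A_n\Omega$ as the full matrix algebra. Let $\Pi_n$ be the projection
onto $\F_n$, and let $\E_nA$ be the element of $\A_n$ which acts on $\F_n$ as
$\Pi_nA\Pi_n$. Then $\E_n$ is a contraction and is the identity on $\A_n$. We call
$A$ almost local, and write $A\in\A_\infty$, if
\[
\|A\|_s:=\|A\|+\sup_{n\ge0}\la n\ra^s\|A-\E_nA\|<\infty\quad\text{for all }s.
\]
Since $\|A-\E_nA\|\le2\,{\rm dist}(A,\A_n)$, this is the usual notion. The norms
make $\A_\infty$ a Fr\'echet algebra. We set $\Pi_{-1}=0$, $\E_{-1}=0$ and
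$A_{(n)}=\E_nA-\E_{n-1}A$, so that $A=\sum_nA_{(n)}$.

\medskip
{\bf Convexity condition:}\ \ We require
\begin{equation}\label{eq:conv}
\nabla^2\omega(k)>0\quad\text{whenever}\quad\omega(k)\le E .
\end{equation}

{\bf Stability condition:}\ \ A particle of low energy should be unable to
decay:
\begin{equation}\label{eq:stab}
\omega(k+k')<\omega(k)+\omega(k')\quad\text{whenever}\quad
\omega(k)+\omega(k')\le E .
\end{equation}
By induction, $\omega(k_1+\dots+k_n)<\sum\omega(k_j)$ if $n\ge2$ and the right-hand
side is at most $E$. By compactness, and since $\omega\ge m$, there is therefore
$\gamma_0\in(0,m]$ such that
\begin{equation}\label{eq:gap0}
\sum_{j=1}^n\omega(k_j)\ge\omega(k)+\gamma_0\quad\text{if}\quad n\ge2,\quad
k=\sum_{j=1}^nk_j,\quad\omega(k)\le E .
\end{equation}

{\bf Symmetry condition:}\ \ This condition keeps the $r$ components from
acquiring different energies. It is void if $r=1$. For a unitary $u$ on $\C^r$
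let $(\tilde uf)(x)=uf(x)$, and for an antiunitary $u$ let
$(\tilde uf)(x)=uf(-x)$. In both cases $\tilde u$ acts on $\hat f(k)$ as $u$. We
assume that there is a set of such $u$ for which the second quantizations
$\Gamma(\tilde u)$ commute with $v$, and that every Hermitian matrix commuting
with this set is scalar.

\medskip
{\bf The scattering states:}\ \ The limits \eqref{eq:HR} are the Haag--Ruelle
states. As usual, they do not depend on the choice of the fields $b_\nu$. Indeed,
let $c^*(f)$ be built in the same way from other odd almost local elements,
with $c^*(f)\Omega_\lambda=b^*(f)\Omega_\lambda$ for
$\supp\hat f\subset\{\eps<E_0\}$. Take smooth $\hat f_j$ for which the sets
$\nabla\eps(\supp\hat f_j)$ are disjoint. By convexity such products form a total
set. The functions $e^{-it\eps}f_j$ have $\ell^1$ norms $O(|t|^d)$, and up to
$O(|t|^{-\infty})$ they live on sets which separate linearly in $t$. Hence each
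factor $(c^*-b^*)(e^{-it\eps}f_j)$ can be anticommuted to the right, where it
annihilates $\Omega_\lambda$, at a cost $O(|t|^{-\infty})$.

\section{The modulation flow}\label{sec:flow}

In this section $\Lambda$ is either $\Z^d$ or a torus $\Lambda_L=(\Z/L\Z)^d$. The
notation of Section~2 makes sense on $\Lambda_L$, with $B_n$ replaced by its
image, and all constants will be independent of $\Lambda$. For observables $A^L$
on $\Lambda_L$ and $A$ on $\Z^d$, we write $A^L\to A$ if
$\sup_L\|A^L\|_s<\infty$ for all $s$ and $\E_nA^L\to\E_nA$ for all $n$. For even
$h\in\A_\infty$ set
\[
\delta_h(A)=i\sum_{x\in\Lambda}[T_xh,A].
\]
The next lemma is a standard consequence of the Lieb--Robinson bound. A proof is
given in Section~\ref{sec:loc}.

\begin{lemma}\label{lem:loc}
The map $(h,A)\mapsto\delta_h(A)$ is continuous on $\A_\infty$. Let $h(t)$ be a
bounded continuous family of even self-adjoint elements of $\A_\infty$. Then
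there is a unique family of automorphisms with $\tau_0={\rm id}$ and
$\partial_t\tau_t(A)=\tau_t\delta_{h(t)}(A)$ for $A\in\A_\infty$. They commute
with translations, preserve parity, and satisfy
\[
\|\tau_t(A)\|_s+\|\tau_t^{-1}(A)\|_s\le C_s\la t\ra^{2s}\|A\|_s ,
\]
where $C_s$ depends only on the bounds for $h$. On bounded sets of $h$, the
element $\tau_t(A)\in\A_\infty$ depends continuously on $t$ and $h$. Finally, if
$h^L(t)\to h(t)$ with bounds uniform in $t$, and $A^L\to A$, then
$\tau_t^L(A^L)\to\tau_t(A)$.
\end{lemma}

We write $h\sim h'$ if $h-h'$ lies in the closed span, in $\A_\infty$, of the
elements $A-T_xA$ with $A$ even. Then $\delta_h=\delta_{h'}$, and $h,h'$ have the
same expectation in every translation invariant state. On a torus they also have
the same sum
\[
\TT(h):=\sum_{x\in\Lambda}T_x(h).
\]
The automorphisms of Lemma~\ref{lem:loc} respect this relation. For even $h$ and
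$\kappa$,
\begin{equation}\label{eq:anti}
\delta_\kappa(h)+\delta_h(\kappa)=i\sum_x(1-T_{-x})[T_x\kappa,h]\sim0 .
\end{equation}

Let $\gamma=\gamma_0/4$. Fix a real even Schwartz function $\chi$ with
$\int\chi=1$ and $\supp\hat\chi\subset(-\gamma,\gamma)$. The function
$F(t)=\int_{-\infty}^t\chi-1_{t>0}$ is odd and rapidly decaying, and $F'$ equals
$\chi$ minus the Dirac mass at $0$. For $|\mu|\le1$ define
\begin{gather}
\kappa_\mu=\int F(t)\tau^\mu_t(v)\,dt,\qquad
\partial_\mu\Theta_\mu=\Theta_\mu\delta_{\kappa_\mu},\quad\Theta_0={\rm id},
\nonumber\\
v_\mu=\int\chi(t)\,\Theta_\mu\tau_t^\mu(v)\,dt .\label{eq:vmu}
\end{gather}
On $\Lambda_L$ we make the same definitions with $h_0$ and $v$ replaced by
$\E_{\lfloor L/4\rfloor}h_0$ and $\E_{\lfloor L/4\rfloor}v$. By
Lemma~\ref{lem:loc}, $\kappa_\mu$ and $v_\mu$ are bounded continuous families of
even self-adjoint elements of $\A_\infty$, and $v^L_\mu\to v_\mu$.

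\begin{lemma}\label{lem:flow}
The group $\Theta_\mu\tau^\mu_t\Theta_\mu^{-1}$ is generated by
$\Theta_\mu(h_\mu)$, and
\[
\Theta_\lambda(h_\lambda)\sim h_0+\int_0^\lambda v_\mu\,d\mu .
\]
Moreover, $v_\mu$ commutes with the operators $\Gamma(\tilde u)$ of the symmetry
condition.
\end{lemma}

\begin{proof}
The first claim holds because $\Theta_\mu$ commutes with translations.
Integration by parts gives
$\delta_{h_\mu}(\kappa_\mu)=v-\int\chi(t)\tau^\mu_t(v)\,dt$. Hence, by
\eqref{eq:anti},
\[
\partial_\mu\Theta_\mu(h_\mu)=\Theta_\mu\big(v+\delta_{\kappa_\mu}(h_\mu)\big)
\sim\Theta_\mu\big(v-\delta_{h_\mu}(\kappa_\mu)\big)=v_\mu .
\]
Conjugation by $\Gamma(\tilde u)$ fixes $h_\mu$. If $u$ is unitary, it commutes
with the whole construction. If $u$ is antiunitary, it changes $\tau^\mu_t$ into
$\tau^\mu_{-t}$ and $\kappa_\mu$ into $-\kappa_\mu$. Being antilinear, it then
commutes with $\delta_{\kappa_\mu}$ and $\Theta_\mu$. It fixes $v_\mu$ since
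$\chi$ is even.
\end{proof}

On $\Z^d$, if $A$ is even and $A\Omega=0$, the sum $\TT(A)$ converges on
$\A_\infty\Omega$, and $\TT(A)B\Omega=-i\delta_A(B)\Omega$. In particular it
depends only on the class of $A$. To bound such sums, let $Q_n^{(j)}\in\A_n$ be
the projection onto the states with at least $j$ particles in $B_n$. On $\Z^d$
let $D$ be the operator of multiplication by
\[
\sum_{i<j}\rho(x_i-x_j)^2,\qquad\rho(x)=\la x\ra^{-d},
\]
where the $x_i$ are the positions of the particles. At most $r$ particles occupy
one site, so $D\les N$. Counting particles and pairs, we find
\begin{equation}\label{eq:count}
\sum_xT_xQ_n^{(1)}\les\la n\ra^dN,\qquad\sum_xT_xQ_n^{(2)}\les\la n\ra^{3d}D .
\end{equation}

\begin{lemma}\label{lem:form}
Let $A\in\A_\infty$ be even and self-adjoint, with $A\Omega=0$. Then
$A_{(n)}=Q_n^{(1)}A_{(n)}Q_n^{(1)}$, and for $\phi,\phi'\in\A_\infty\Omega$ and
$n\ge-1$,
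\begin{align}
|\la\phi',\TT(A)\phi\ra|&\les\|A\|_{d+2}\|N^{1/2}\phi'\|\,\|N^{1/2}\phi\|,
\label{eq:form1}\\
\|(1-\Pi_n)Aa^*_{y\nu}\Omega\|&\le C_s\|A\|_{2s+2}\la n\ra^{-s}\la y\ra^{-s}.
\label{eq:kernel}
\end{align}
If $\Lambda=\Z^d$ and $A$ also annihilates all one-particle states, then
\begin{equation}\label{eq:form2}
|\la\phi',\TT(A)\phi\ra|\les\|A\|_{3d+2}\|D^{1/2}\phi'\|\,\|D^{1/2}\phi\| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $A$ annihilates the states with fewer than $j$ particles, where $j=1$ or
$2$. The same is true of $\Pi_nA\Pi_n$, and so
$\E_nA=Q^{(j)}_n(\E_nA)Q_n^{(j)}$. Since $Q_{n-1}^{(j)}\le Q_n^{(j)}$, also
$A_{(n)}=Q^{(j)}_nA_{(n)}Q_n^{(j)}$. Thus
\[
|\la\phi',\TT(A)\phi\ra|\le\sum_n\|A_{(n)}\|\sum_x
\|T_x(Q_n^{(j)})\phi'\|\,\|T_x(Q_n^{(j)})\phi\| .
\]
Cauchy--Schwarz and \eqref{eq:count} give \eqref{eq:form1} and
\eqref{eq:form2}. The vector $A_{(l)}a^*_{y\nu}\Omega$ vanishes unless $y\in B_l$,
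and in that case it lies in $\F_l$. So only $l\ge\max(|y|_\infty,n+1)$ contribute
to \eqref{eq:kernel}.
\end{proof}

\section{The bootstrap argument}

Let $P$ denote the projection onto the states with at least two particles.

\begin{prop}\label{prop:dress}
Let $\Lambda=\Z^d$ and let $|\lambda|$ be small. Then
\[
\Theta_\lambda(h_\lambda)\sim e_\lambda+h_0+w,
\]
where $e_\lambda\in\R$, the element $w$ is even and self-adjoint and commutes with
the $\Gamma(\tilde u)$, and
\[
w\Omega=0,\qquad\|w\|_s\le C_s|\lambda| .
\]
Moreover, if $\hat f$ is smooth and supported in $\{\omega<E\}$, then
\begin{equation}\label{eq:dec}
P\,\TT(w)a^*(f)\Omega=0 .
\end{equation}
\end{prop}

\begin{proof}
We may assume $\lambda>0$. On each $\Lambda$ put
\[
c_\mu=\la\Omega,v_\mu\Omega\ra,\qquad e_\mu=\int_0^\mu c_{\mu'}\,d\mu',\qquad
w_\mu=\int_0^\mu(v_{\mu'}-c_{\mu'})\,d\mu',\qquad w=w_\lambda .
\]
In view of Lemma~\ref{lem:flow}, only $w\Omega=0$ and \eqref{eq:dec} need proof.

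We first work on $\Lambda_L$. The matrices $\tilde H_\mu=\TT(\Theta_\mu h_\mu)$
commute with translations, and
\[
\tilde H_\mu=L^de_\mu+\dG(\omega^L)+\TT(w_\mu),\qquad
\partial_\mu\tilde H_\mu=\TT(v_\mu).
\]
Here $\omega^L$ is a partial sum of the Fourier series of $\omega$. By
\eqref{eq:vmu},
$v_\mu=\int\chi(t)e^{it\tilde H_\mu}\Theta_\mu(v)e^{-it\tilde H_\mu}dt$. Hence
\begin{equation}\label{eq:filter}
\la\phi',v_\mu\phi\ra=\la\phi',\TT(v_\mu)\phi\ra=0
\end{equation}
for eigenvectors $\phi,\phi'$ of $\tilde H_\mu$ whose eigenvalues differ by at
least $\gamma$. This has the following consequence. Let $\mathcal V$ be a
subspace which is invariant under $\tilde H_\mu$ for all $\mu$ in an interval.
Suppose that the lowest $j$ eigenvalues of $\tilde H_\mu|_{\mathcal V}$ stay at
distance at least $\gamma$ from the others. Then their spectral projection
{\em does not depend on $\mu$}. Indeed, first order perturbation theory expresses
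its derivative through the matrix elements \eqref{eq:filter}.

Let $\vartheta=\gamma_0/(8E+8\gamma_0)$, and take $L$ so large that
$|\omega^L-\omega|\le\vartheta\omega$. Our {\em bootstrap assumption} is that for
$0\le\mu\le\mu_*$, where $\mu_*\le\lambda$, the lowest eigenvalue of
$\tilde H_\mu$ is simple and lies at least $\gamma$ below the next one. It holds
for small $\mu_*$. Under this assumption the ground state is $\Omega$ for all
$\mu\le\mu_*$. Then \eqref{eq:filter} gives $v_\mu\Omega=c_\mu\Omega$, whence
$w_\mu\Omega=0$. By \eqref{eq:form1}, if $\lambda$ is small independently of $L$,
\begin{equation}\label{eq:sandwich}
(1-2\vartheta)\,\dG(\omega)\le\tilde H_\mu-L^de_\mu\le(1+2\vartheta)\,\dG(\omega).
\end{equation}
Thus the gap is at least $3\gamma_0/4>\gamma$. Eigenvalues of matrices are
continuous, so the assumption and \eqref{eq:sandwich} hold up to
$\mu_*=\lambda$.

Next, let $k\in\frac{2\pi}L\Z^d$ with $\omega(k)\le E$, and let $\mathcal V$ be
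the space of vectors of total momentum $k$ orthogonal to $\Omega$. By
\eqref{eq:gap0}, \eqref{eq:sandwich} and the min-max principle, the lowest $r$
eigenvalues of $\tilde H_\mu|_{\mathcal V}$ are separated from the others by at
least
\[
(1-2\vartheta)(\omega(k)+\gamma_0)-(1+2\vartheta)\omega(k)\ge\gamma_0/2 .
\]
Their spectral subspace is therefore the same as at $\mu=0$, where it consists
of the one-particle states of momentum $k$. So $\TT(w)$ preserves these states.

It remains to let $L\to\infty$. We have $w^L\to w$, and hence $w\Omega=0$. Let
$\phi$ be a vector of the occupation number basis with at least two particles.
For $k$ as above we have shown that
\begin{equation}\label{eq:sumk}
\sum_{x,y\in\Lambda_L}e^{ik\cdot(x+y)}\la T_{-x}\phi,\,w^La^*_{y\nu}\Omega\ra=0 .
\end{equation}
By \eqref{eq:kernel} the terms are $O(\la x\ra^{-s}\la y\ra^{-s})$ uniformly in
$L$, and each of them converges. Every point of $\{\omega<E\}$ is a limit of
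admissible $k$. Hence \eqref{eq:sumk} holds on $\Z^d$ for all $k$ in this set.
Integrating against $\hat f_\nu(k)$ proves \eqref{eq:dec}.
\end{proof}

\section{The reference Hamiltonian}

From now on $\Lambda=\Z^d$. We first identify the vacuum.

\begin{lemma}\label{lem:vac}
For small $|\lambda|$ the unique vacuum is
$A\mapsto\la\Omega,\Theta_\lambda(A)\Omega\ra$, and it is invariant under
$\tau^\lambda_t$. Its GNS representation is $A\mapsto\Theta_\lambda(A)$ on
$\Hil=\F$, with $\Omega_\lambda=\Omega$. The form domain of $H_\lambda$ is that of
$N$, the space $\A_\infty\Omega$ is a core, and on this core
\[
H_\lambda=\dG(\omega)+\TT(w)\ge\tfrac m2N .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a translation invariant state and $n_0=\dG(p_0)$. The two-point
function of $\varphi$ is of positive type, so
$\varphi(h_0)\ge m\varphi(n_0)$. By Lemma~\ref{lem:form},
\[
|\varphi(w)|\le\sum_n\|w_{(n)}\|\varphi(Q_n^{(1)})\les|\lambda|\varphi(n_0).
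\]
Thus $\varphi(\Theta_\lambda h_\lambda)\ge e_\lambda+\frac m2\varphi(n_0)$. The
value $e_\lambda$ is attained by the Fock state and by no other. This identifies
the vacuum and its representation.

The group $\Theta_\lambda\tau^\lambda_t\Theta_\lambda^{-1}$ is generated by
$h_0+w$, which annihilates $\Omega$. It therefore preserves the Fock state, and
$H_\lambda=\TT(h_0+w)$ on $\A_\infty\Omega$. This space is dense and invariant
under $e^{itH_\lambda}$, hence a core. It is also a core for $N$. On it
$\frac m2N\le H_\lambda\les N$ by \eqref{eq:form1}, so the form domains agree.
\end{proof}

We next remove the one-particle part of $w$. Call $\phi\in\F$ {\em localized} if
$\|(1-\Pi_n)\phi\|=O(n^{-\infty})$. For such $\phi$ let $C_n(\phi)$ be the element
of $\A_n$ which acts on $\F_n$ as the rank one operator
$|(\Pi_n-\Pi_{n-1})\phi\ra\la\Omega|$, and set
\[
C(\phi)=\sum_nC_n(\phi)\in\A_\infty .
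\]
This is linear in $\phi$, and odd if $\phi$ has odd particle number. Also
$C(\phi)\Omega=\phi$ and $\|C_n(\phi)\|\le\|(1-\Pi_{n-1})\phi\|$. If $\phi=P\phi$,
then
\begin{equation}\label{eq:CQ}
C_n(\phi)=Q_n^{(2)}C_n(\phi),
\end{equation}
so that $C(\phi)^*$ annihilates the states with at most one particle.

\begin{lemma}\label{lem:resum}
Let $A$ be as in Lemma~\ref{lem:form}, and suppose that the sum $\TT(A)$
annihilates all states $a^*_{y\nu}\Omega$. Then \eqref{eq:form2} holds, with
$\|A\|_s$ in place of $\|A\|_{3d+2}$ for some $s=s(d)$.
\end{lemma}

\begin{proof}
Let ${\mathsf k}$ be the compression of $A$ to the one-particle space, and let
$\phi_{y\nu}=T_{-y}PAa^*_{y\nu}\Omega$. Define
\[
q=\dG({\mathsf k}),\qquad g=\sum_{y,\nu}T_y\big(C(\phi_{y\nu})a_{0\nu}\big).
\]
By \eqref{eq:kernel}, the kernel of ${\mathsf k}$ decays rapidly in both
variables, and $\|(1-\Pi_n)\phi_{y\nu}\|$ decays rapidly in $n$ and $y$. Hence $q$
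and $g$ are even and almost local, and each of their norms is bounded by a norm
of $A$.

We have $g\Omega=0$ and $ga^*_{y\nu}\Omega=PAa^*_{y\nu}\Omega$, while $g^*$
annihilates the states with at most one particle. So the self-adjoint element
$A'=A-q-g-g^*$ annihilates all such states, and \eqref{eq:form2} applies to it.

By hypothesis $\sum_x{\mathsf k}(y+x,y'+x)=0$ and
$\sum_y\phi_{y\nu}=P\,\TT(A)a^*_{0\nu}\Omega=0$. The first identity gives
$q\sim0$. The second gives
$g\sim\sum_\nu C(\sum_y\phi_{y\nu})a_{0\nu}=0$. Thus $\TT(A)=\TT(A')$.
\end{proof}

Fix $E_0<E_1<E_2<E$. Let $\eta$ be a real smooth function on $\T^d$ which
vanishes on $\{\omega\le E_2\}$ and equals $1$ near $\{\omega\ge E\}$. Put
\[
G=\big(D+\dG(\eta^2)\big)^{1/2} .
\]
Then $G$ commutes with $N$, and $G^2\les N$.

\begin{prop}\label{prop:ref}
For small $|\lambda|$ there are a real function $\eps$ with
$\|\eps-\omega\|_{C^s}\le C_s|\lambda|$ and a self-adjoint operator $K$ with
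$\|K\|\les|\lambda|$ such that, in the sense of forms,
\[
H_\lambda=\Href+GKG,\qquad\Href=\dG(\eps).
\]
\end{prop}

\begin{proof}
The compression of $\TT(w)$ to the one-particle space commutes with
translations. By \eqref{eq:kernel} its symbol $\Sigma(k)$ is a smooth Hermitian
matrix, of size $O(\lambda)$ in each $C^s$. It commutes with all $u$ of the
symmetry condition, and is therefore scalar. Set $\eps=\omega+\Sigma$ and
$q=\frac12\dG(p_0\Sigma+\Sigma p_0)$, so that $\TT(q)=\dG(\Sigma)$.

The vectors $\Phi_\nu=P\,\TT(w)a^*_{0\nu}\Omega$ have odd particle number. By
\eqref{eq:kernel} they satisfy
$\|(1-\Pi_n)\Phi_\nu\|\le C_s|\lambda|\la n\ra^{-s}$. Define
\[
\xi=\sum_\nu C(\Phi_\nu)\,a(\eta\delta_{0\nu}).
\]
For rapidly decaying $f$ we obtain, using \eqref{eq:dec} in the last step,
\[
\TT(\xi)a^*(f)\Omega=\sum_{x,\nu}(\eta f)_\nu(x)T_x\Phi_\nu
=P\,\TT(w)a^*(\eta f)\Omega=P\,\TT(w)a^*(f)\Omega .
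\]
Moreover $\xi\Omega=0$, and $\xi^*$ annihilates the states with at most one
particle. So Lemma~\ref{lem:resum} applies to $A=w-q-\xi-\xi^*$, all of whose
norms are $O(\lambda)$. On the other hand, \eqref{eq:CQ} and \eqref{eq:count} give
\begin{align*}
|\la\phi',\TT(\xi)\phi\ra|&\le\sum_{n,\nu}\|C_n(\Phi_\nu)\|\sum_x
\|T_x(Q_n^{(2)})\phi'\|\,\|a(\eta\delta_{x\nu})\phi\|\\
&\les|\lambda|\,\|D^{1/2}\phi'\|\,\|\dG(\eta^2)^{1/2}\phi\| .
\end{align*}
Since $H_\lambda-\Href=\TT(A)+\TT(\xi)+\TT(\xi^*)$, we conclude that
\[
|\la\phi',(H_\lambda-\Href)\phi\ra|\les|\lambda|\,\|G\phi'\|\,\|G\phi\| .
\]
This extends from $\A_\infty\Omega$ to the common form domain, and the Riesz
representation theorem yields $K$.
\end{proof}

\section{Estimates for the reference problem}\label{sec:free}

Choose a smooth $\zeta$ with $0\le\zeta\le1$ which equals $1$ on
$\{\omega\le E_1\}$ and is supported in $\{\omega<E_2\}$. Then $\eta\zeta=0$. For
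small $|\lambda|$ we have $\eps\ge m/2$, and $\nabla^2\eps\ge c>0$ on $\supp\zeta$
by \eqref{eq:conv}. On the tensor product of $n$ one-particle spaces, let
$U_j(t)$ be $e^{-it\eps}\zeta$ acting on the $j$th particle. Let
$U(t)=\prod_jU_j(t)$ and $\rho_{ij}=\rho(x_i-x_j)$.

\begin{lemma}\label{lem:disp}
For any two pairs $i\ne j$ and $k\ne l$, uniformly for small $|\lambda|$,
\begin{equation}\label{eq:disp}
\int_\R|\la\phi',\rho_{ij}U(t)\rho_{kl}\phi\ra|\,dt\les\|\phi'\|\,\|\phi\| .
\end{equation}
\end{lemma}

\begin{proof}
Particles which belong to neither pair contribute commuting contractions and
can be ignored. We use the following form of stationary phase. If $S$ and $A$
range over bounded subsets of $C^\infty(\T^d)$, with $S$ real and
$\nabla^2S\ge c$ on $\supp A$, then the kernel of the multiplier $e^{-itS}A$ is
uniformly $O(\la t\ra^{-d/2})$. In particular, since $\rho\in\ell^2$,
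\begin{equation}\label{eq:sp}
\|\rho(\cdot-y)\,e^{-itS}A\,\rho(\cdot-y')\|\les\la t\ra^{-d/2}
\quad\text{for all }y,y' .
\end{equation}
The right-hand side is integrable because $d\ge3$.

{\em One common particle.} This is the charge transfer case. We have
\[
\rho_{12}U_1U_2U_3\rho_{13}=U_3\,(\rho_{12}U_1\rho_{13})\,U_2 .
\]
For fixed $x_2,x_3$ the middle factor is bounded by \eqref{eq:sp}.

{\em Equal pairs.} At total momentum $p$, the operator $U_1U_2$ acts in the
variable $x_1-x_2$ as the multiplier
\[
e^{-it(\eps(k)+\eps(p-k))}\zeta(k)\zeta(p-k).
\]
The phase is uniformly convex on the support of the amplitude. So \eqref{eq:sp}
gives $\|\rho_{12}U_1U_2\rho_{12}\|\les\la t\ra^{-d/2}$.

{\em Disjoint pairs.} The last bound also holds with $\zeta^2$ in place of
$\zeta$. By the $TT^*$ argument,
$\int\|\rho_{12}U_1(t)U_2(t)\phi\|^2dt\les\|\phi\|^2$, and likewise for the
adjoints of the $U_j$. Since
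\[
\la\phi',\rho_{12}U_1U_2U_3U_4\rho_{34}\phi\ra
=\la\rho_{34}U_3^*U_4^*\phi',\,\rho_{12}U_1U_2\phi\ra,
\]
Cauchy--Schwarz in $t$ finishes the proof.
\end{proof}

Below we regard $G$ as a bounded map from the form domain of $N$ to $\F$, and
from $\F$ to the dual of that domain.

\begin{prop}\label{prop:res}
For small $|\lambda|$, and all non-real $z$ with ${\rm Re}\,z\le E_0$,
\[
\|G(\Href-z)^{-1}G\|+\|G(H_\lambda-z)^{-1}G\|\les1 .
\]
\end{prop}

\begin{proof}
Let $R(z)=(\Href-z)^{-1}$. Choose $n_1$ with $n_1m/2>E_1$, and set
$Z=1(N\le n_1)\Gamma(\zeta)$. Both $Z$ and $\Href$ are functions of the momenta.
Where $Z\ne1$, either $N>n_1$ or some particle has $\omega>E_1$. In both cases
$\Href\ge(E_0+E_1)/2$ if $|\lambda|$ is small. Since also $\Href\ge mN/2$, we have
$|\Href-z|\gtrsim N+1$ there. As $G^2\les N$, it follows that
\[
\|G(1-Z)R(z)G\|\les1 .
\]

The operator $GZR(z)G$ preserves the particle number and vanishes for $N>n_1$.
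On the $n$-particle space, $\|G\phi\|$ is the norm of the column with entries
$\rho_{ij}\phi$, $i<j$, and $\eta_i\phi$, where $\eta_i$ acts on the $i$th
particle. Thus $G$ may be replaced by this column on the left and by its adjoint
on the right. The entries involving $\eta_i$ drop out because $\eta\zeta=0$. For
${\rm Im}\,z>0$ the remaining entries are
\[
i\int_0^\infty e^{izt}\rho_{ij}U(t)\rho_{kl}\,dt .
\]
These are bounded by Lemma~\ref{lem:disp}, and there are at most $n_1^4$ of them.
The case ${\rm Im}\,z<0$ follows by taking adjoints. This proves the bound for
$\Href$, with a constant independent of $\lambda$.

By Proposition~\ref{prop:ref} and the resolvent identity,
\[
\big(1+GR(z)GK\big)\,G(H_\lambda-z)^{-1}G=GR(z)G .
\]
Since $\|K\|\les|\lambda|$, the first factor has a uniformly bounded inverse for
small $|\lambda|$.
\end{proof}

\section{Scattering}

We now prove Theorem~\ref{thm:main2}. Part 1 of Definition~\ref{def:AC} is
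Lemma~\ref{lem:vac}. For part 2 set $b_\nu=\Theta_\lambda^{-1}(a_{0\nu})$. In the
representation of Lemma~\ref{lem:vac}, the operator $b^*(f)$ becomes $a^*(f)$. If
$\hat f$ is supported in $\{\eps<E_0\}$, then $\eta f=0$ and hence
$Ga^*(f)\Omega=0$. So part 2 follows from Proposition~\ref{prop:ref}.

For part 3 we use Kato's theorem in its local form~\cite[Theorem XIII.30]{RS4}.
It says that if $G$ is bounded relative to a self-adjoint operator $H$, and
$G(H-z)^{-1}G$ is uniformly bounded for non-real $z$ with real part in an interval
$I$, then $\int\|Ge^{-itH}\phi\|^2dt\les\|\phi\|^2$ for $\phi=1_I(H)\phi$. By
Proposition~\ref{prop:res},
\begin{equation}\label{eq:smooth}
\int_\R\|Ge^{-itH}\phi\|^2dt\les\|\phi\|^2\quad\text{for}\quad
\phi=1(H<E_0)\phi,\quad H\in\{\Href,H_\lambda\}.
\end{equation}

Let $(H,H')$ be the pair $(\Href,H_\lambda)$ in either order. Both operators are
nonnegative. Let $\phi$ have $H$-spectral support in a compact subset of
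$(-\infty,E_0)$, and choose $g\in C_c(-\infty,E_0)$ equal to $1$ on that set. For
any $\phi'$,
\[
\Big|\frac d{dt}\la\phi',g(H')e^{itH'}e^{-itH}\phi\ra\Big|\le
\|K\|\,\|Ge^{-itH'}g(H')^*\phi'\|\,\|Ge^{-itH}\phi\| .
\]
By \eqref{eq:smooth} and Cauchy--Schwarz, $g(H')e^{itH'}e^{-itH}\phi$ converges in
norm as $t\to\pm\infty$.

To remove $g(H')$, note that $Ge^{-itH}(H+1)^{-1}\phi$ is square integrable and
uniformly continuous in $t$, and so tends to zero. By the resolvent identity,
\[
\big((H'+1)^{-1}-(H+1)^{-1}\big)e^{-itH}\phi\to0 .
\]
This holds for all $\phi$ with the same spectral support, so it extends to
powers of the resolvents. By the Weierstrass theorem
$(g(H')-g(H))e^{-itH}\phi\to0$, that is, $(1-g(H'))e^{-itH}\phi\to0$.

By density, the strong limits of $e^{itH'}e^{-itH}$ therefore exist on
$1(H<E_0)\F$. They are isometric, intertwine $H$ with $H'$, and commute with
translations. The limits for the two orders of the pair are inverse to each
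other. Hence
\[
\W_\pm=\mathop{\rm s\text{-}lim}_{t\to\pm\infty}e^{itH_\lambda}e^{-it\Href}
\]
is unitary from $1(\Href<E_0)\F$ onto $1(H_\lambda<E_0)\Hil$. Finally,
\[
e^{itH_\lambda}e^{-it\Href}a^*(f_1)\cdots a^*(f_n)\Omega
=e^{itH_\lambda}a^*(e^{-it\eps}f_1)\cdots a^*(e^{-it\eps}f_n)\Omega ,
\]
which is the vector on the right-hand side of \eqref{eq:HR}. The products allowed
there are total in $1(\Href<E_0)\F$. This completes the proof of
Theorem~\ref{thm:main2}.\qed

\section{Locality of the dynamics}\label{sec:loc}

Here we prove Lemma~\ref{lem:loc}. The commutator $[T_xh_{(j)},A_{(n)}]$ vanishes
unless $|x|_\infty\le j+n$, and it belongs to $\A_{n+2j}$. Summation gives
$\|\delta_h(A)\|_s\le C_s\|h\|_{s+d+2}\|A\|_{s+d+2}$.

Any finite set of pairs $(x,j)$ defines a dynamics $\tau_{t,t'}$ with Hamiltonian
$\sum T_xh_{(j)}(t)$. Suppose that only $j\le R$ occur, where $R\ge1$. The
Lieb--Robinson bound, see \cite{NSY} for fermions and time-dependent
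interactions, then states that
\begin{equation}\label{eq:LR}
\|[\tau_{t,t'}(A),B]\|\les|X|\,\|A\|\,\|B\|\,e^{J|t-t'|-{\rm dist}(X,Y)/2R}
\end{equation}
if $A$ is supported in $X$ and $B$ is even and supported in $Y$. Here
$J=C\sup_t\sum_j\la j\ra^{2d}\|h_{(j)}(t)\|$ does not depend on $R$.

Following \cite{MKN}, we truncate the range of the interaction. Let $\tau^{(n)}$ be
defined by the pairs with $|x|_\infty\le n$ and $j\le\sqrt n$. It preserves
$\A_{2n}$. Let $\tau'$ be defined by any larger finite set, and let
$A\in\A_{\lfloor n/2\rfloor}$. Duhamel's formula bounds
$\|\tau_t'(A)-\tau^{(n)}_t(A)\|$ by the time integral of the norms of the
commutators of $\tau^{(n)}_{t',t}(A)$ with the omitted terms. Only terms whose
support meets $B_{2n}$ contribute. Those with $j>\sqrt n$ have total norm
$O(n^{-\infty})$. The others lie at distance at least $n/2-\sqrt n$ from the
support of $A$, and \eqref{eq:LR} applies with $R=\sqrt n$. Consequently, for
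some $c>0$, all $s$ and all $A\in\A_\infty$,
\begin{equation}\label{eq:approx}
\|\tau'_t(A)-\tau_t^{(n)}(\E_{\lfloor n/2\rfloor}A)\|\le C_s\la n\ra^{-s}\|A\|_s
\quad\text{for }|t|\le c\sqrt n .
\end{equation}
The same holds for the inverses.

Thus $\tau'_t$ converges, as the set of pairs increases, to an automorphism
$\tau_t$ which satisfies \eqref{eq:approx}. It commutes with translations, and the
differential equation passes to the limit in integrated form. If $\hat\tau$ is
another solution, then $\hat\tau_t\tau_t^{-1}(A)$ has zero derivative, which gives
uniqueness. Using \eqref{eq:approx} for $n\gtrsim\la t\ra^2$ and the trivial bound
otherwise, we obtain $\|\tau_t^{\pm1}(A)\|_s\le C_s\la t\ra^{2s}\|A\|_s$.

The approximation in \eqref{eq:approx} solves a linear ODE in the finite
dimensional algebra $\A_{2n}$, and this algebra is the same on $\Z^d$ and on large
tori. This proves the statement about $L\to\infty$, as well as continuity in the
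norm of $\A$. Continuity in $\A_\infty$ follows, since a norm convergent sequence
which is bounded in all $\|\cdot\|_s$ converges in each of them.\qed

\section{Verification of the needed properties for Wilson fermions}

We deduce Theorem~\ref{thm:main1} from Theorem~\ref{thm:main2}, with $d=3$, $r=4$,
$E_0=nm$ and $E=(n+1)m$. We use the standard representation, in which
$\beta={\rm diag}(1,-1)$ and $\alpha_j$ has the Pauli matrix $\sigma_j$ in both
off-diagonal blocks. Put $s_j=\sin k_j$ and
$\omega=(|s|^2+{\mathsf m}^2)^{1/2}$.

\subsection{Particles and antiparticles}

The Foldy--Wouthuysen matrix
\[
U=\frac{\omega+\beta{\mathsf h}}{\sqrt{2\omega(\omega+{\mathsf m})}}
=\exp\Big(\frac{\beta\,\alpha\cdot s}{|s|}
\arctan\frac{|s|}{\omega+{\mathsf m}}\Big)
\]
is unitary, the exponent is smooth on $\T^3$, and $U{\mathsf h}U^*=\beta\omega$.
Consider the antiunitary operators
\[
(Jg)(x)=i\beta\alpha_2\,\overline{g(x)},\qquad
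(Yg)(x)={\rm diag}(\sigma_2,-\sigma_2)\,\overline{g(-x)} .
\]
The first anticommutes with $\beta$ and ${\mathsf h}$, and $J^2=1$. The second
commutes with $\beta$ and ${\mathsf h}$, and $Y^2=-1$. Both commute with $U$. Let
$\iota$ embed $\C^2$ as the upper components. For $f=(f_+,f_-)$ with values in
$\C^2\oplus\C^2$ define
\[
a^*(f)=\psi^*(U^*\iota f_+)+\psi(U^*J\iota f_-),
\]
where $\psi^*(g)$ is linear and $\psi(g)$ antilinear in $g$. These operators obey
the anticommutation relations and generate the algebra. The free part of (GN)
evolves them by $f\mapsto e^{it\omega}f$. Its density is quadratic, and so it is
equivalent to $h_0$ plus a constant.

The passage from $\psi$ to $a$ consists of an on-site transformation and the time
one map of a quadratic almost local density. By Lemma~\ref{lem:loc}, both fields
define the same algebra $\A_\infty$. Hence (GN) has the form \eqref{eq:H} with
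$v=(\psi_0^*\beta\psi_0)^2$.

\subsection{The symmetry condition}

Since ${\rm tr}\,\beta=0$, the element $\psi_0^*\beta\psi_0$ is fixed by each of
the maps
\[
\psi^*(g)\mapsto\psi^*(e^{i\theta}g),\qquad\psi^*(g)\mapsto\psi^*(Yg),\qquad
\psi^*(g)\mapsto\psi(Jg),
\]
the second of which is extended antilinearly. The first multiplies $f_\pm$ by
$e^{\pm i\theta}$. The second acts on $f_+$ by $Y$ and on $f_-$ by $JYJ$, that is,
by a reflection combined with an antiunitary map of $\C^2$ whose square is $-1$.
The third exchanges $f_+$ and $f_-$.

A Hermitian matrix commuting with the first map is block diagonal. If it also
commutes with the second, each $2\times2$ block has a double eigenvalue and is
scalar. The third map forces the two scalars to agree.

\subsection{The convexity and stability conditions}

For $k\in[-\pi,\pi]^3$,
\[
\omega(k)^2\ge m^2+2\sum_j(1-\cos k_j)\ge m^2+4\pi^{-2}|k|^2 .
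\]
So $\{\omega\le E\}$ lies in the ball $|k|\le\pi(n+1)m/2$. As $m\to0$, the function
$m^{-1}\omega(m\xi)$ converges to $\sqrt{1+|\xi|^2}$ in $C^2$ on
$|\xi|\le\pi(n+1)$. The limit has positive definite Hessian and is strictly
subadditive. By compactness, \eqref{eq:conv} and \eqref{eq:stab} hold for
$m<m_0(n)$. This proves Theorem~\ref{thm:main1}.\qed

\begin{remark}
The form of the interaction entered only through its symmetries.
Theorem~\ref{thm:main1} therefore holds for every even, self-adjoint, almost
local density which is invariant under the three maps above, that is, under
phase rotations, $PT$ and charge conjugation.
\end{remark}

\end{document}
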